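\documentclass[a4paper,UKenglish]{lipics-v2021}
\usepackage{amsmath,amssymb}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\sur}{sur}
\DeclareMathOperator{\dist}{dist}
\nolinenumbers
\hideLIPIcs

\title{Planar Maximum Matching is in NC}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Parallel algorithms}
\keywords{maximum matching, planar graphs, non-zero circulation, T-join}

\begin{document}
\maketitle

\begin{abstract}
Perfect matchings in planar graphs can be counted and constructed in $\NC$.
The usual reduction from maximum matching to perfect matching destroys
planarity, however, and even the \emph{size} of a maximum matching in a planar
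graph was not known to be computable in $\NC$ unless the graph is bipartite.

We show that a maximum matching can be constructed in $\NC$ in every planar
graph, and more generally in graphs of bounded genus. Under polynomially
bounded edge weights we also find a maximum matching of least weight. The
result comes from a meta-theorem: the size of a maximum matching is in $\NC$ on
every minor-closed class in which non-zero circulation weights and the sizes of
minimum $T$-joins can be computed in $\NC$.

The main step is a structural theorem about arbitrary connected graphs of odd
order. The local minima of the function that sends a vertex $x$ to the size of
a minimum $(V\setminus\{x\})$-join contain a Hall-type obstruction that accounts
for a third of the unmatched vertices. Circulation weights on a bipartite minor
let us find and remove such an obstruction, and logarithmically many rounds
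suffice.
\end{abstract}

\section{Introduction}
Whether matching has a fast deterministic parallel algorithm is one of the
oldest questions about the power of randomness. Randomized algorithms with
polylogarithmic depth and polynomially many processors have been known for
decades~\cite{MVV87}. They were derandomized with quasipolynomially many
processors, first for bipartite graphs~\cite{FGT16} and then for all
graphs~\cite{ST17}. Recently Chatterjee, Ghosh, Gurjar, Raj and
Thierauf~\cite{CGGRT26} placed bipartite matching in $\NC$; see
also~\cite{KS26}. Their criterion rests on Hall's theorem and does not cover
graphs with odd cycles. For general graphs there has been progress in catalytic
logspace~\cite{CDKMS26}, but to our knowledge membership in $\NC$ is still open.

Planar graphs have long been the main test case. Kasteleyn's
method~\cite{Kas67} counts their perfect matchings in $\NC$~\cite{Vaz89}, and
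Anari and Vazirani~\cite{AV20} and Sankowski~\cite{San18} showed how to
construct one in $\NC$. These results concern \emph{perfect} matchings. In
general graphs a \emph{maximum} matching is obtained by adding vertices adjacent
to everything, but this is not available in the plane. Nor can we count maximum
matchings instead, since that is $\#\mathsf{P}$-hard in planar
graphs~\cite{Vad01}. The bipartite planar case was solved
in~\cite{DKKM18,San18}. For arbitrary planar graphs, Datta, Kulkarni, Kumar and
Mukherjee~\cite{DKKM18} reduced the construction of a maximum matching to the
computation of its size, and left the latter open.

Our bipartite subroutine uses an idea found in the dynamic meta-theorems of Datta, Gupta,
Jain, Mukherjee, Sharma and Tewari~\cite{DGJMST21}. A \emph{non-zero
circulation} (see Section~\ref{sec:prelims}), unlike an arbitrary isolating
weight function, stays valid in every subgraph. One can therefore put further
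weights in the higher-order bits to decide which vertices or edges take part in
a solution, and let the circulation isolate the rest. Choosing the vertices that
take part is exactly what Kasteleyn's method cannot do. On the other hand,
circulations isolate matchings only in bipartite graphs, whereas Kasteleyn's
method has no trouble with odd cycles. In this work we alternate between the two
tools and settle the static, non-bipartite problem, which~\cite{DGJMST21} does
not consider.

\begin{theorem}\label{thm:main}
In planar graphs, and in graphs of any fixed orientable genus, a maximum
matching can be constructed in $\NC$. If the edges have polynomially bounded
integer weights, then a maximum matching of least weight can be constructed in
$\NC$. In planar graphs the size of a maximum matching is computable in $\NC^3$.
\end{theorem}

The algorithm for the size uses only two properties of these graphs.

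\begin{theorem}\label{thm:meta}
Let $\calG$ be a minor-closed class of graphs on which polynomially bounded
non-zero circulation weights and the sizes of minimum $T$-joins can be computed
in $\NC$. Then the size of a maximum matching and the Gallai--Edmonds
decomposition can be computed in $\NC$ on $\calG$.
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
Problem & Bipartite planar & Planar, bounded genus\\
\hline
Perfect matching, search & $\NC$~\cite{TV12} & $\NC$~\cite{AV20,San18}\\
Maximum matching, size & $\NC$~\cite{DKKM18,San18} & \framebox{$\NC$}\\
Maximum matching, search & $\NC$~\cite{DKKM18,San18} & \framebox{$\NC$}\\
Least-weight maximum matching & $\NC$~\cite{San18} & \framebox{$\NC$}\\
\hline
\end{tabular}
\caption{Earlier bounds and the \framebox{new} ones. For the boxed entries a
quasi-$\NC$ bound follows from~\cite{ST17}.}
\end{table}

\subparagraph*{Main Technical Contributions}
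A $T$-join is a relaxation of a matching in which a path may run through
vertices that are already matched. Minimum joins are computable by Kasteleyn's
method. Their size says little about the deficiency $\df(G)$, the number of
vertices missed by a maximum matching, because two such vertices may be far
apart. We look instead at how the size \emph{varies}. For a connected graph of
odd order let $\mu(x)$ be the size of a minimum $(V\setminus\{x\})$-join, and
call a connected, locally minimal plateau of $\mu$ a \emph{basin}.

(1) \emph{Basins witness a third of the deficiency.} We show that some family of
factor-critical basins outnumbers its neighbours by more than $\df(G)/3$
(Theorem~\ref{thm:basins}). This holds whether or not $G$ is planar. The proof
looks at the tree of blossoms of an optimal dual solution. If a certain subtree
has many leaves, then each leaf supplies an obstruction. If it has few leaves,
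then the join can be turned into a matching that nearly meets the bound given by
the basins.

(2) \emph{Peeling off the obstruction.} The basins and their neighbours form a
bipartite minor of $G$, to which circulation weights apply. A maximum matching
of this minor identifies a part of $G$ whose contribution to the deficiency is
known exactly. Deleting that part reduces the deficiency by a constant factor,
so a constant-factor witness leads to an exact algorithm.

Several ingredients are due to others. Up to an additive constant, $\mu$ is the
distance function of Seb\H{o}~\cite{Seb90}, who showed that its level sets
generalize the Gallai--Edmonds decomposition. The blossom systems we use go back
to Edmonds~\cite{Edm65}. Their relation to the optimal matchings of
vertex-deleted subgraphs appears in the work of Cygan, Gabow and
Sankowski~\cite{CGS15}, and was used for parallel algorithms in~\cite{San18}.
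The bipartite subroutine adapts the stacked weights
of~\cite{DKKM18,DGJMST21}, and the passage from size to search
follows~\cite{DKKM18}. What is new is the bound in~(1) and its use in~(2).

\subparagraph*{Organization}
Section~\ref{sec:prelims} fixes notation and states the results that we cite.
Section~\ref{sec:circ} derives the peeling step from non-zero circulations.
Sections~\ref{sec:size} and~\ref{sec:search} give the algorithms for size and
search. They rely on the theorem on basins, which is proved in
Section~\ref{sec:basins}. Section~\ref{sec:concl} lists open problems, and two
standard lemmas are proved in the appendix.

\section{Preliminaries and Notations}\label{sec:prelims}
Graphs are simple and undirected, and $n$ is the number of vertices. For a set
$X$ of vertices, $N(X)$ is the set of vertices outside $X$ that have a neighbour
in $X$. All weights in algorithms are integers bounded by a polynomial in $n$.

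\subparagraph*{Matchings}
A vertex not covered by a matching is \emph{exposed}. The \emph{deficiency}
$\df(G)$ is the number of vertices exposed by a maximum matching. It has the
parity of $n$ and is additive over components. A graph is
\emph{factor-critical} if deleting any one vertex leaves a graph with a perfect
matching. Such a graph is connected and has odd order. Unless it is a single
vertex, all its degrees are at least two.

A \emph{critical family} in $G$ is a family $\calK$ of pairwise disjoint vertex
sets, each inducing a factor-critical graph, with no edge between two different
members. We write $N(\calK)=N(\bigcup\calK)$ and define the \emph{surplus} as
$\sur(\calK)=|\calK|-|N(\calK)|$.

Let $D$ be the set of vertices exposed by at least one maximum matching, let
$A=N(D)$, and let $C$ be the set of remaining vertices. The triple $(D,A,C)$ is
the \emph{Gallai--Edmonds decomposition}.

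\begin{proposition}[{\cite[Section 3.2]{LP86}}]\label{prop:GE}
The graph $G[D]$ has $|A|+\df(G)$ components, all of them factor-critical. A
matching is maximum if and only if it consists of a perfect matching of $G[C]$,
a matching of all but one vertex inside each component of $G[D]$, and edges that
match the vertices of $A$ into distinct components of $G[D]$.
\end{proposition}

\subparagraph*{Joins and Basins}
For $T\subseteq V$, a \emph{$T$-join} is a set of edges in which exactly the
vertices of $T$ have odd degree. Let $\tau(G,T)$ be the least size of a
$T$-join, or $\infty$ if there is none. If $G$ is connected and $|T|$ is even,
then $\tau(G,T)$ is the least total distance of a partition of $T$ into
pairs~\cite{EJ73}. Note that $G$ has a perfect matching if and only if
$\tau(G,V)=n/2$.

For a connected graph $G$ of odd order, put $\mu(x)=\tau(G,V\setminus\{x\})$. A
\emph{basin} is a non-empty set $K$ such that $G[K]$ is connected, $\mu$ is
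constant on $K$, and $\mu$ is strictly larger at every vertex of $N(K)$. Each
basin is a component of the subgraph induced by a level set of $\mu$. Distinct
basins are disjoint and non-adjacent, so the basins that induce factor-critical
graphs form a critical family.

\subparagraph*{Weights and Circulations}
A \emph{non-zero circulation} assigns integers $\gamma(u,v)=-\gamma(v,u)$ to the
two orientations of each edge so that the sum around every cycle of $G$ is
non-zero. For non-negative weight functions $w_1,\dots,w_k$ we write
$\langle w_1,\dots,w_k\rangle$ for $\sum_i\beta^{k-i}w_i$, where $\beta$ exceeds
the total weight of all edges under each $w_i$. This function compares edge sets
lexicographically.

\begin{proposition}\label{prop:known}
On graphs of any fixed orientable genus, the following can be computed in $\NC$:
\begin{enumerate}
\item a polynomially bounded non-zero circulation~\cite{TV12,DKTV12};
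\item the least weight of a perfect matching, or the fact that there is
none~\cite{Kas67,Vaz89,KMV08,EK14};
\item a perfect matching of least weight, if there is
one~\cite{AV20,AV20b,San18}.
\end{enumerate}
On planar graphs the first two are in $\NC^2$.
\end{proposition}

The following consequence is proved in Appendix~\ref{app:join}.

\begin{lemma}\label{lem:join}
On graphs of any fixed orientable genus, $\tau(G,T)$ can be computed in $\NC$.
On planar graphs it can be computed in $\NC^2$.
\end{lemma}

\section{Peeling from non-zero circulation}\label{sec:circ}
We first stack weights above a circulation, as
in~\cite[Section~4]{DGJMST21} and~\cite{DKKM18}.

\begin{lemma}\label{lem:bip}
Given a bipartite graph $F$ with a polynomially bounded non-zero circulation
$\gamma$ and non-negative edge weights $c$, a maximum matching of least
$c$-weight can be found in $\NC^2$.
\end{lemma}
\begin{proof}
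Call the two sides of $F$ left and right. Attach a new pendant right vertex to
every left vertex, and number all right vertices. Let $\Gamma$ bound $|\gamma|$.
For an edge $e$ with left end $a$ and right end $b$, define
\[
(w_1,w_2,w_3,w_4)(e)=
\begin{cases}
(0,\ c(e),\ b,\ \Gamma+\gamma(a,b)) & \text{if $e$ is an edge of $F$,}\\
(1,\ 0,\ b,\ \Gamma) & \text{if $e$ is new,}
\end{cases}
\]
and put $W=\langle w_1,w_2,w_3,w_4\rangle$. Among the matchings that cover the
left side, let $M$ have least $W$-weight. By the choice of $w_1$ and $w_2$, its
edges in $F$ form a maximum matching of least $c$-weight.

We claim that $M$ is unique. Suppose that $M'$ is another optimum, and take a
component of $M\triangle M'$. It can be switched in either matching, so its
$M$-edges and its $M'$-edges have equal weight under every $w_i$. If the
component is a path, then its ends are distinct right vertices, and the
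$w_3$-weights differ. If it is a cycle, then it lies in $F$, and the
$w_4$-weights differ by its circulation. Both cases are impossible.

Let $X$ be the left-by-right matrix with entry $t^{W(e)}$ for each edge $e$ and
zeros elsewhere. By the Cauchy--Binet formula, $\det(XX^{\top})$ is the sum of
the squares of the maximal minors of $X$. Its lowest term is therefore
$t^{2W(M)}$. This term disappears on setting the entry of $e$ to zero if and
only if $e\in M$. All these determinants have polynomial degree and can be
computed in $\NC^2$~\cite{BCP83}.
\end{proof}

In a non-bipartite graph we apply this lemma to the minor defined by a critical
family.

\begin{lemma}\label{lem:peel}
Let $\calG$ be a minor-closed class on which polynomially bounded non-zero
circulations can be computed in $\NC$. Given $G\in\calG$ and a critical family
$\calK$ in $G$, we can compute in $\NC$ a vertex set $R$ and an integer $s$ with
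\[
\df(G)=s+\df(G-R)\qquad\text{and}\qquad
s\ge\max_{\calS\subseteq\calK}\sur(\calS).
\]
\end{lemma}
\begin{proof}
Let $F$ be the bipartite graph on $\calK$ and $N(\calK)$ in which $K$ is
adjacent to the vertices of $N(K)$. The members of $\calK$ are connected, so $F$
is a minor of $G$. We can thus find a maximum matching $M$ of $F$ by
Lemma~\ref{lem:bip}. Let $s$ be the number of members of $\calK$ that $M$ leaves
exposed. At most $|N(\calS)|$ members of any $\calS\subseteq\calK$ are matched,
so $s\ge\sur(\calS)$.

Let $\calK_0$ consist of the exposed members and all members reachable from them
by $M$-alternating paths. Put $A_0=N(\calK_0)$ and $R=A_0\cup\bigcup\calK_0$.
Since there is no augmenting path, $M$ matches $A_0$ onto the non-exposed
members of $\calK_0$. Hence $|\calK_0|=|A_0|+s$.

The members of $\calK_0$ are factor-critical, so $G[R]$ has a matching that
exposes exactly $s$ vertices. This gives $\df(G)\le s+\df(G-R)$.

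Conversely, take any matching of $G$, and suppose that $j$ of its edges leave
$R$. Each of them has an end in $A_0$. So at most $|A_0|-j$ members of $\calK_0$
receive a matching edge from outside. All members have odd size, and hence at
least $s+j$ vertices of $R$ are exposed. The restriction of the matching to
$G-R$ exposes at least $\df(G-R)$ vertices, of which only $j$ are covered in
$G$. In total at least $s+\df(G-R)$ vertices are exposed.
\end{proof}

\section{Maximum Matching Size in $\NC$}\label{sec:size}
The critical families that we pass to Lemma~\ref{lem:peel} come from the
following theorem, whose proof is in Section~\ref{sec:basins}.

\begin{theorem}\label{thm:basins}
Every connected graph $G$ of odd order has a family $\calS$ of factor-critical
basins with $\sur(\calS)\ge(\df(G)+2)/3$.
\end{theorem}

\begin{lemma}\label{lem:round}
Let $\calG$ be as in Theorem~\ref{thm:meta}. Given $G\in\calG$, we can compute
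in $\NC$ a vertex set $R$ and an integer $s\ge\df(G)/6$ with
$\df(G)=s+\df(G-R)$.
\end{lemma}
\begin{proof}
We treat the components in parallel, so assume that $G$ is connected. Using
$\tau$ we can test any induced subgraph for a perfect matching, and hence also
for factor-criticality. By deleting at most two vertices in all possible ways,
we decide whether $\df(G)\le2$ and, if so, find its value. In that case we
return $R=V$ and $s=\df(G)$.

Now let $\df(G)\ge3$. If $n$ is odd, put $G'=G$. If $n$ is even, put $G'=G-v$,
where $v$ is the first vertex that is not a cut vertex. In both cases $G'$ is
connected and has odd order. Compute $\mu$ on $G'$, find the components of its
level sets, and keep those that are factor-critical basins. They form a critical
family $\calK$ in $G'$, and so also in $G$. We return the output of
Lemma~\ref{lem:peel} for $G$ and $\calK$.

It remains to bound $s$. If $n$ is odd, then $s\ge\df(G)/3$ by
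Theorem~\ref{thm:basins}. If $n$ is even, then $\df(G)\ge4$ and
$\df(G')\ge\df(G)-1$. Putting $v$ back lowers the surplus of any family by at
most one. Therefore
\[
s\ \ge\ \frac{\df(G')+2}{3}-1\ \ge\ \frac{\df(G)-2}{3}\ \ge\ \frac{\df(G)}{6}.
\qedhere
\]
\end{proof}

We can now prove the meta-theorem.

\begin{proof}[Proof of Theorem~\ref{thm:meta}]
Apply Lemma~\ref{lem:round}, add $s$ to a counter that starts at zero, replace
$G$ by $G-R$, and repeat. The counter plus the deficiency of the current graph
always equals the deficiency of the input. Each round multiplies the current
deficiency by at most $5/6$. After $\lfloor\log_{6/5}n\rfloor+1$ rounds it is
zero, and the counter holds $\df(G)$. The size of a maximum matching is
$(n-\df(G))/2$.

A vertex $v$ lies in $D$ if and only if $\df(G-v)=\df(G)-1$. So $n$ further runs
in parallel give the Gallai--Edmonds decomposition.
\end{proof}

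\begin{remark}
The circulations are used only to find the matching $M$ in
Lemma~\ref{lem:peel}. If the algorithm of~\cite{CGGRT26} is used there instead,
Theorem~\ref{thm:meta} extends to every class that is closed under induced
subgraphs and on which $\tau$ is computable in $\NC$.
\end{remark}

\section{Maximum Matching Search in $\NC$}\label{sec:search}
Once the Gallai--Edmonds decomposition is known, the search problem splits into
perfect matching problems and one bipartite problem, as in~\cite{DKKM18}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Graphs of genus at most $g$ form a minor-closed class. By
Proposition~\ref{prop:known} and Lemma~\ref{lem:join}, Theorem~\ref{thm:meta}
applies to it. In planar graphs each of the $O(\log n)$ rounds is in $\NC^2$,
which gives the $\NC^3$ bound for the size.

Let $c$ be the edge weights, with $c=0$ in the unweighted case. All maximum
matchings have the same number of edges, so we may assume that $c\ge0$. Compute
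$(D,A,C)$. For each component $K$ of $G[D]$ and each $v\in K$, compute the least
weight $m(K,v)$ of a perfect matching of $K-v$, and let $m(K)=\min_v m(K,v)$.
Form the bipartite minor $F$ of $G$ on $A$ and the components of $G[D]$, and
give its edge $aK$ the weight
\[
\min\{\,c(av)+m(K,v)-m(K)\ :\ v\in K,\ av\in E\,\}\ \ge\ 0 .
\]
By Proposition~\ref{prop:GE}, the maximum matchings of $F$ are those that cover
$A$. Moreover, the least weight of a maximum matching of $G$ that induces a
given one of them equals its weight in $F$ plus a constant. The constant is
$\sum_K m(K)$ plus the least weight of a perfect matching of $G[C]$.

Find a least-weight maximum matching of $F$ by Lemma~\ref{lem:bip}. Replace each
of its edges $aK$ by an edge $av_K$ that attains the minimum above. For each
unmatched component $K$, choose $v_K$ with $m(K,v_K)=m(K)$. Finally, use
Proposition~\ref{prop:known} to add least-weight perfect matchings of $G[C]$ and
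of all the graphs $K-v_K$, in parallel.
\end{proof}

\section{Basins witness a third of the deficiency}\label{sec:basins}
In this section we prove Theorem~\ref{thm:basins}. The objects introduced here
serve only the analysis, and the algorithm never computes them. Let $G$ be
connected and of odd order $n$. The case $n=1$ is trivial, so let $n\ge3$. For
distinct vertices put
\[
w(u,v)=2\dist_G(u,v)-2 .
\]
This is an even non-negative integer, and it is zero exactly on the edges of
$G$. For distinct $u,v,u'$ the triangle inequality reads
\begin{equation}\label{eq:triangle}
w(u,u')\le w(u,v)+w(v,u')+2 .
\end{equation}
We describe $\mu$ by a dual solution for $w$, and use it to cut $V$ into
factor-critical pieces with charges $-1$, $0$ or $1$. The pieces of charge $1$
turn out to be basins. We then bound both the surplus and the deficiency in
terms of the charges.

\subsection{Blossom systems}
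A family of sets is \emph{laminar} if any two of its members are disjoint or
nested. The \emph{children} of a member are the maximal members properly
contained in it, and it is their \emph{parent}. A set \emph{separates} $u$ and
$v$ if it contains exactly one of them.

\begin{definition}\label{def:system}
A \emph{blossom system} is a laminar family $\calB$ of odd subsets of $V$ that
contains $V$ and all singletons, together with real numbers $z_B$ for
$B\in\calB$. We require that $z_V=0$, that $z_B>0$ whenever $1<|B|<n$, and the
following.
\begin{description}
\item[(B1)] For all distinct $u,v$, the sum of $z_B$ over the sets $B$ that
separate $u$ and $v$ is at most $w(u,v)$. The pair is \emph{tight} if equality
holds.
\item[(B2)] For each non-singleton $B\in\calB$, the graph $Q_B$ is
factor-critical. Its nodes are the children of $B$, and two of them are adjacent
if some tight pair has one vertex in each.
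\end{description}
\end{definition}

We write $z_v$ for $z_{\{v\}}$; this number may be negative. Each $Q_B$ has at
least three nodes. Put $\zeta(B)=\sum_{B'\supseteq B}z_{B'}$ and
$\pi(v)=\zeta(\{v\})$. If $u$ and $v$ lie in different children of $B$, then
(B1) says that
\begin{equation}\label{eq:feasible}
\pi(u)+\pi(v)-2\zeta(B)\le w(u,v).
\end{equation}
The next lemma is a form of matching duality~\cite{Edm65,CGS15}. A proof is
given in Appendix~\ref{app:system}.

\begin{lemma}\label{lem:system}
A blossom system exists. In any blossom system, $\pi(x)+2\mu(x)$ does not depend
on $x$.
\end{lemma}

Fix a blossom system for the rest of the section.

\begin{claim}\label{clm:integral}
Every $z_B$ is an integer, and $z_v\ge-1$ for every vertex $v$.
\end{claim}
\begin{claimproof}
By Lemma~\ref{lem:system}, any two values of $\pi$ differ by an even integer.
For a non-singleton $B$, take a tight pair $u,v$ in different children of $B$.
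Then $\zeta(B)-\pi(u)=(\pi(v)-\pi(u)-w(u,v))/2$ is an integer. So any two values
of $\zeta$ differ by an integer, and each $z_B$ with $B\ne V$ is such a
difference.

Now let $B$ be the parent of $\{v\}$. The node $\{v\}$ has degree at least two
in $Q_B$. Hence there are tight pairs $vu$ and $vu'$ such that $v,u,u'$ lie in
three different children of $B$. By \eqref{eq:feasible}, \eqref{eq:triangle} and
tightness,
\[
\pi(u)+\pi(u')-2\zeta(B)\ \le\ w(u,u')\ \le\
\pi(u)+\pi(u')+2\pi(v)-4\zeta(B)+2 .
\]
Thus $z_v=\pi(v)-\zeta(B)\ge-1$.
\end{claimproof}

\subsection{Atoms and their charges}
Call a non-singleton $B\in\calB$ \emph{flat} if all its children are singletons
$\{v\}$ with $z_v=0$, and \emph{composite} otherwise. A tight pair inside a flat
set has $w=0$ and so is an edge of $G$. By (B2), every flat set therefore
induces a factor-critical subgraph of $G$.

If $V$ is flat, then $\df(G)=1$ and $\mu$ is constant, and $\calS=\{V\}$ proves
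Theorem~\ref{thm:basins}. So assume that $V$ is composite. An \emph{atom} is a
flat set, or a singleton whose parent is composite. The atoms partition $V$, and
each induces a factor-critical graph. The composite sets form a tree with root
$V$, and every atom is a child of a composite set.

The \emph{charge} of an atom $K$ is $z_K$. If $K$ and $K'$ are distinct atoms
with the same parent, and $u\in K$ and $u'\in K'$ form a tight pair, then
\begin{equation}\label{eq:siblings}
z_K+z_{K'}=w(u,u')\in\{0,2,4,\dots\}.
\end{equation}

\begin{claim}\label{clm:positive}
An atom $K$ of positive charge has charge $1$ and is a basin. For each
$v\in N(K)$, the set $\{v\}$ is an atom of charge $-1$ with the same parent as
$K$.
\end{claim}
\begin{claimproof}
Since $G$ is connected, $N(K)$ is not empty. Take any edge $uv$ with $u\in K$
and $v\notin K$. The sets that separate $u$ and $v$ are $K$, the singleton
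$\{v\}$, the singleton $\{u\}$ with $z_u=0$ if $K$ is flat, and some number
$q\ge0$ of further non-singleton sets. Each of the latter has $z_B\ge1$. By
(B1),
\[
z_K+z_v+q\le w(u,v)=0 .
\]
As $z_K\ge1$ and $z_v\ge-1$, this forces $z_K=1$, $z_v=-1$ and $q=0$.

Since $q=0$, the parent of $K$ contains $v$ and the parent of $\{v\}$ contains
$u$. By laminarity the two parents coincide. In particular $\{v\}$ is an atom,
and $\pi(v)=\pi(u)-2$. Finally, $\pi$ is constant on $K$. By
Lemma~\ref{lem:system}, $\mu$ is constant on $K$ and larger by one on $N(K)$, so
$K$ is a basin.
\end{claimproof}

Thus all charges lie in $\{-1,0,1\}$. For a composite set $B$, let $s(B)$ be the
total charge of those children of $B$ that are atoms. Put
\[
\sigma=\sum_{B\text{ composite}}\max\{s(B),0\}.
\]
Let $\ell$ be the number of leaves in the tree of composite sets, that is, the
number of composite sets all of whose children are atoms.

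\begin{claim}\label{clm:surplus}
Some family $\calS$ of factor-critical basins has $\sur(\calS)\ge\sigma$.
\end{claim}
\begin{claimproof}
Let $\calS$ consist of the atoms of charge $1$ whose parent $B$ has $s(B)>0$. By
Claim~\ref{clm:positive} they are basins, and every vertex of $N(\calS)$ is an
atom of charge $-1$ with one of these parents. Among the children of these
parents, the atoms of charge $1$ outnumber those of charge $-1$ by exactly
$\sigma$.
\end{claimproof}

\begin{claim}\label{clm:leaves}
Every leaf $B$ has a child of charge $1$ and satisfies $s(B)\ge1$. Consequently
$\ell\le\sigma$.
\end{claim}
\begin{claimproof}
Suppose that no child of $B$ has positive charge. Flat children have positive
charge, so all children are singletons. Each has a neighbour in $Q_B$, so by
\eqref{eq:siblings} each has charge zero. Then $B$ is flat, a contradiction.

So let $K$ be a child of charge $1$. A perfect matching of $Q_B-K$ pairs up the
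other children. By \eqref{eq:siblings} each pair has non-negative total charge.
\end{claimproof}

\subsection{Construction of a large matching}
The error term in the next claim depends on the number of leaves of the tree,
and not on its size.

\begin{claim}\label{clm:matching}
$\df(G)\le\sigma+2(\ell-1)$.
\end{claim}
\begin{claimproof}
In each composite set $B$, \emph{mark} one child. If $B$ is a leaf, mark an atom
of charge $1$. Otherwise mark a composite child. In a rooted tree with $\ell$
leaves, marking one child of each inner node leaves exactly $\ell-1$ non-root
nodes unmarked. So there are $\ell-1$ unmarked composite sets other than $V$.

For each composite $B$, pair up its unmarked children along edges of $Q_B$. This
is possible by (B2). Whenever two atoms of total charge zero are paired, a tight
pair between them is an edge of $G$ by \eqref{eq:siblings}. Take that edge, and
extend it to a perfect matching of the two atoms using their factor-criticality.
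In every other atom, take a matching that exposes one vertex. This defines a
matching of $G$.

We compare its exposed vertices with the charges. Each atom falls into exactly
one of the following cases.
\begin{enumerate}
\item It is paired with an atom, and their total charge is $0$. The two atoms
contain no exposed vertex.
\item It is paired with an atom, and their total charge is not $0$. The total
charge is then $2$ by \eqref{eq:siblings}, and the two atoms contain two exposed
vertices.
\item It is marked. It has charge $1$ and one exposed vertex.
\item It is paired with a composite set. It has charge at least $-1$ and one
exposed vertex.
\end{enumerate}
In the first three cases the number of exposed vertices equals the charge. The
last case occurs at most $\ell-1$ times, with an excess of at most two each
time. The total charge of all atoms is $\sum_B s(B)\le\sigma$, and the claim
follows.
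\end{claimproof}

\begin{proof}[Proof of Theorem~\ref{thm:basins}]
Claims~\ref{clm:leaves} and~\ref{clm:matching} give $\df(G)\le3\sigma-2$. The
family from Claim~\ref{clm:surplus} therefore has surplus at least
$\sigma\ge(\df(G)+2)/3$.
\end{proof}

\section{Conclusion}\label{sec:concl}
We have shown that maximum matching is in $\NC$ for planar and bounded genus
graphs. Minimum joins locate factor-critical pieces that account for a constant
fraction of the deficiency, and non-zero circulations decide which of these
pieces keep an exposed vertex. Two questions remain open. The first is to find
in $\NC$ a planar matching of maximum weight, with polynomially bounded weights
and no constraint on its size. Our proof does not cover this, because
Claim~\ref{clm:positive} depends on all edges having the same length. The second
is whether the uniform $\mathsf{DynFO}$ bound of~\cite{DGJMST21} for the size of
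a maximum matching extends from bipartite planar graphs to all planar graphs.

\appendix
\section{The Details from Section~\ref{sec:prelims}}\label{app:join}
The reduction from joins to perfect matchings uses a chain of triangles, an idea
due to Fisher~\cite{Fis66}.

\begin{proof}[Proof of Lemma~\ref{lem:join}]
If an isolated vertex lies in $T$, then $\tau(G,T)=\infty$. Otherwise discard
the isolated vertices and embed $G$, which takes logarithmic space~\cite{EK14}.

Let $v$ be a vertex with edges $e_1,\dots,e_d$ in cyclic order. Let $t_v=1$ if
$v\in T$, and $t_v=0$ otherwise. Replace $v$ by triangles $a_ib_ic_i$ for
$1\le i\le d$, linked by the edges $b_ia_{i+1}$ for $i<d$. If
$d\not\equiv t_v\pmod 2$, add a pendant vertex at $a_1$. Attach $e_i$ to $c_i$.
This gadget can be drawn in a small disc around $v$, so the genus does not grow.
Give the original edges weight $1$ and the gadget edges weight $0$.

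We claim that for $P\subseteq\{c_1,\dots,c_d\}$, the gadget minus $P$ has a
perfect matching if and only if $|P|\equiv t_v\pmod 2$. The condition is
necessary, because the order of the gadget has the parity of $t_v$. For
sufficiency, match the pendant vertex to $a_1$ if it exists, and process the
triangles in order. When we reach triangle $i$, its remaining vertices include
$b_i$. If there are two, match them to each other. If there are one or three,
match $b_i$ to $a_{i+1}$, and in the latter case also $a_i$ to $c_i$. By parity,
exactly two vertices remain in the last triangle.

So the sets of original edges that occur in perfect matchings are exactly the
$T$-joins. Hence $\tau(G,T)$ is the least weight of a perfect matching, which
Proposition~\ref{prop:known} provides.
\end{proof}

\section{The Details from Section~\ref{sec:basins}}\label{app:system}
\begin{proof}[Proof of Lemma~\ref{lem:system}]
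\emph{Existence.} A \emph{partial system} is a laminar family $\calL$ of odd
proper subsets of $V$ that contains all singletons, with numbers $z_B$ that
satisfy (B1), (B2), and $z_B\ge0$ for $|B|>1$. Its \emph{value} is
$\sum_Bz_B$. The singletons with $z=0$ form a partial system.

The value is bounded. Indeed, arrange $V$ on a circle so that every member of
$\calL$ is an interval. Each member separates exactly two consecutive pairs.
Summing (B1) over the consecutive pairs shows that twice the value is at most
$n\max w$. Once we fix $\calL$ and a set of pairs that must be tight to witness
(B2), the admissible vectors $z$ form a polyhedron. There are finitely many such
choices, so some partial system has maximum value.

From this system remove, one at a time, the non-singleton sets with $z_B=0$.
This preserves the value and all the sums in (B1). It also preserves (B2),
because expanding a node of a factor-critical graph into a factor-critical graph
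gives a factor-critical graph.

Let $Q$ be the graph on the maximal members of $\calL$ in which two members are
adjacent if a tight pair joins them. It has odd order. Suppose that it is not
factor-critical, and let $(D,A,C)$ be its Gallai--Edmonds decomposition. By
Proposition~\ref{prop:GE}, $Q[D]$ has more than $|A|$ components. They are
factor-critical, so none of them is all of $Q$. For each component, the union
$B$ of its nodes is an odd proper subset of $V$. Add $B$ to $\calL$ with $z_B=0$
if it is new, and then increase $z_B$ by $\varepsilon$. Also decrease $z_B$ by
$\varepsilon$ for each node $B\in A$.

For a pair inside one maximal member of the new family, the sum in (B1) is
unchanged. Hence (B2) holds for the old and the new sets. The sum grows only for
a pair with one vertex in a component of $Q[D]$ and the other neither in that
component nor in a node of $A$. Such a pair was not tight. For small
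$\varepsilon>0$ we thus obtain a partial system of larger value, a
contradiction. So $Q$ is factor-critical, and adding $V$ with $z_V=0$ gives a
blossom system.

\emph{Potentials.} Fix a blossom system and a vertex $x$, and put
$Z=\sum_{B\in\calB}z_B$. By the definition of $w$, the least $w$-weight of a
partition of $V\setminus\{x\}$ into pairs is $2\mu(x)-(n-1)$. It suffices to
show that this weight also equals $\sum_{B\not\ni x}z_B=Z-\pi(x)$.

Consider any such partition. The singleton $\{x\}$ separates no pair, and every
other singleton separates exactly one. Every non-singleton $B\not\ni x$
separates at least one pair, since it is odd. All non-singleton sets have
$z_B\ge0$. Summing (B1) over the pairs shows that the weight is at least
$\sum_{B\not\ni x}z_B$.

For equality we show the following by induction on $B\in\calB$. For each
$y\in B$, the set $B\setminus\{y\}$ has a partition into tight pairs such that a
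member $B'\subseteq B$ separates no pair if $y\in B'$, and exactly one pair
otherwise. This is trivial for singletons. For a larger $B$, use (B2) to pair up
the children that do not contain $y$, and choose a tight pair between each two
paired children. Every child now has one designated vertex, either $y$ or an end
of a chosen pair. Apply the induction hypothesis to each child with its
designated vertex.

A member $B'$ inside a child is then separated once by the child's own pairs if
it misses the designated vertex. It is separated once by a chosen pair if it
contains a designated vertex other than $y$. If it contains $y$, it is not
separated at all. The set $B$ itself separates no pair. This completes the
induction, and the case $B=V$, $y=x$ gives a partition of weight
$\sum_{B\not\ni x}z_B$.
\end{proof}
\end{document}
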